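# Critical elliptic problems are solvable on every domain with nontrivial homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a smooth bounded domain whose reduced integral homology is nonzero. We prove that the critical $p$-Laplace equation has a positive solution in Ω for every $1<p<n$. We prove the same for the Lane–Emden system at every point of the critical hyperbola, which includes the critical biharmonic Navier problem. For the Laplacian, this removes the restriction to $\mathbb Z/2$ coefficients from the Bahri–Coron theorem. It answers Brezis' question on non-contractible domains unless the fundamental group is nontrivial and perfect. For the Laplacian we also prove that, if all positive solutions are nondegenerate, their number is at least the total reduced Betti number of Ω over any field.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^n$ is a bounded connected open set with smooth boundary. We study the equation

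$$-\Delta_p u=u^{p^*-1},\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega, \tag{I}$$

where $1<p<n$ and $p^*=np/(n-p)$, and the system

$$-\Delta u=v^s,\quad -\Delta v=u^r,\quad u,v>0\ \text{ in }\Omega,\qquad u=v=0\ \text{ on }\partial\Omega, \tag{II}$$

where $n\ge3$, $r,s>0$ and $\frac1{r+1}+\frac1{s+1}=\frac{n-2}{n}$. Solutions have finite energy: $u\in W^{1,p}_0$ in (I), and $u\in W^{2,(s+1)/s}$, $v\in W^{2,(r+1)/r}$ in (II). For $s=1$, (II) is the Navier problem

$$\Delta^2u=u^{\frac{n+4}{n-4}},\quad u>0\ \text{ in }\Omega,\qquad u=\Delta u=0\ \text{ on }\partial\Omega .$$

Pohozaev identities exclude solutions on strictly star-shaped domains. The basic question is which domains carry solutions, and how many.

### Previous results

To my knowledge, the best previous results are the following.

* **The Laplacian.** Bahri and Coron [BC] solved (I) for $p=2$ when $H_j(\Omega;\mathbb Z/2)\neq0$ for some $j\ge1$. Brezis [Br] asked whether it suffices that Ω is not contractible. The two hypotheses differ for $n\geq4$. Recent versions of the method, such as [RRY], still use $\mathbb Z/2$ coefficients.
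* **The Navier problem.** Ebobisse and Ould Ahmedou [EO] proved existence under the same $\mathbb Z/2$ hypothesis. Ben Ayed, El Mehdi and Hammami [BEH] showed, for $n\ge6$, that the energy of solutions on thin annuli tends to infinity as the width tends to zero.
* **Problem (I) with $p\ne2$.** Existence was known for certain symmetric domains (Mercuri and Pacella [MP]) and for domains with a small hole (Mercuri, Sciunzi and Squassina [MSS]).
* **Problem (II).** Apart from radial solutions on annuli and the two scalar cases above, existence was known for domains with a small hole, in a range of exponents (Jin and Kim [JK]).
* **Multiplicity.** Multiple positive solutions were known for perturbed or symmetric domains; see Rey [R1] and Clapp and Faya [CF]. The latter describe the general case as largely open.

### New results

Fix $\rho>0$ such that $K=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)\ge\rho\}$ is a smooth manifold with boundary and a deformation retract of $\overline\Omega$. Every small ρ has this property. Put

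$$b(\Omega)=\max_{\ell\text{ prime}}\ \sum_{j\ge1}\dim H_j(\Omega;\mathbb F_\ell).$$

By the universal coefficient theorem, $b(\Omega)>0$ if and only if $H_j(\Omega;\mathbb Z)\ne0$ for some $j\ge1$.

**Theorem A.** *Suppose $H_j(\Omega;\mathbb Z)\ne0$ for some $j\ge1$. Then (I) has a solution for every $1<p<n$, and (II) has a solution for every $(r,s)$ on the critical hyperbola. The solution can be chosen with $\int u^{p^*}$, respectively $\int u^{r+1}$, at most $C|\Omega|\rho^{-n}$, where $C$ depends only on $n$ and the exponents.*

By [BEH], the energy bound cannot be replaced by one depending only on the topology.

The theorem is new even for the Laplacian, in every dimension $n\ge4$. For example, the set $\{((1-|z|)z,z^3):|z|\le1\}\subset\mathbb C^2\subset\mathbb R^n$ is a disc attached to a circle by a map of degree three. A regular neighbourhood of it has $H_1=\mathbb Z/3$ and has the $\mathbb Z/2$ homology of a point.

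**Corollary.** *If Ω is not contractible and $\pi_1(\Omega)$ is not a nontrivial perfect group, then (I) and (II) have solutions. In particular, Brezis' question has a positive answer for all simply connected domains.*

Indeed, if the reduced homology vanishes, then $\pi_1(\Omega)$ is perfect, hence trivial by hypothesis. The theorems of Hurewicz and Whitehead then make Ω contractible. One case of Brezis' question is **not** settled here: domains with the integral homology of a point and a nontrivial fundamental group.

**Theorem B.** *Let $p=2$ and $n\ge3$. Suppose every solution $u$ of (I) is nondegenerate, that is, $-\Delta-\frac{n+2}{n-2}u^{4/(n-2)}$ has trivial kernel in $H^1_0(\Omega)$. Then (I) has at least $b(\Omega)$ solutions.*

### Method

We follow the scheme of Bahri and Coron: map weighted configurations of points to multi-bubble functions, and relate consecutive energy levels by a cap product and a boundary map. We change its implementation in three ways.

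1. We superpose bubbles by $(\sum w_i^p)^{1/p}$ instead of adding them. A classical convexity inequality [BBL, DS] makes the normalized energy subadditive. The many-bubble estimate then follows from a rough estimate for two bubbles.
2. We define the cap product through the energy measure of a function. No parametrization of multi-bubble functions and no linearized operator is needed.
3. We use explicit cycles in symmetric joins (for these spaces see [KK]) instead of fundamental classes of manifolds. The cycles are modelled on divided powers in the bar construction. The special role of odd degrees is already visible in [Br], for rational coefficients.

## 2. Variational setting and compactness

We treat both problems together, using a Banach space $\mathcal B$ and a bounded operator $T:\mathcal B\to L^q(\Omega)$.

* **Case I.** Let $q=p^*$, $\mathcal B=W_0^{1,p}(\Omega)$, $\|w\|=\|\nabla w\|_p$ and $Tw=w$.
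* **Case II.** By symmetry assume $r\ge s$. Let $p=(s+1)/s$, $q=r+1$ and $\mathcal B=L^p(\Omega)$, and let $T$ be the inverse of the Dirichlet operator $-\Delta$. Here $1/p-1/q=2/n$.

In both cases $1<p<q$. Define $\bar p\in(1,n)$ by $1/\bar p=1/q+1/n$. Then $T$ is bounded into $W_0^{1,\bar p}(\Omega)$. Primes on exponents denote Hölder conjugates.

### 2.1. Known results

**(F1) Bubbles in Case I.** Every nonzero nonnegative solution in $D^{1,p}(\mathbb R^n)$ is a translate and dilate of $U=c_{n,p}(1+|x|^{p'})^{-(n-p)/p}$, which is extremal for the Sobolev inequality [CGS, DMMS, Ve, Sc]. There is no nonzero nonnegative solution in $D_0^{1,p}$ of a half-space [MW, Theorem 1.1].

**(F2) Bubbles in Case II.** Up to translation and dilation, the system has exactly one nonzero nonnegative solution $(U,V)\in L^{r+1}(\mathbb R^n)\times L^{s+1}(\mathbb R^n)$. Both components are smooth, positive, radial and decreasing. Symmetry is proved in [Ha, Theorem 1.1], and radial uniqueness in [HV]. By the existence of extremals [Lb], $V^s$ is therefore extremal for the Newtonian potential from $L^p$ to $L^q$. By [HV], as $|x|\to\infty$ we have $V\asymp|x|^{2-n}$ and

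$$U\asymp\begin{cases}|x|^{2-n}&\text{if }s>\frac n{n-2},\\ |x|^{2-n}\log|x|&\text{if }s=\frac n{n-2},\\ |x|^{2-s(n-2)}&\text{if }s<\frac n{n-2}.\end{cases}$$

**(F3) Profile decomposition** [So, Ja]. Let $(u_j)$ be bounded in $D^{1,\bar p}(\mathbb R^n)$. Along a subsequence there are at most countably many nonzero weak limits $u^i$ of rescalings $(h_j^i)^{n/q}u_j(x_j^i+h_j^i\,\cdot)$ such that

$$\lim_{l\to\infty}\limsup_{j\to\infty}\Big\|u_j-\sum_{i\le l}(h_j^i)^{-n/q}u^i\big((\cdot-x_j^i)/h_j^i\big)\Big\|_q=0 .$$

The rescalings are orthogonal: $|\log(h^i_j/h^{i'}_j)|+|x^i_j-x^{i'}_j|/h^i_j\to\infty$ for $i\ne i'$.

Write $U(t)$ for the value of $U$ on $|x|=t$. By (F1) and (F2), in both cases

$$U^{q-1}\in L^1(\mathbb R^n),\qquad U(t)\asymp t^{-\beta}\ \text{ or }\ U(t)\asymp t^{-\beta}\log t\quad(t\to\infty), \tag{2.1}$$

for some $\beta>0$. In Case II, integrability follows from $V=O(|x|^{2-n})$, and $\beta>0$ follows from $s>2/(n-2)$. Moreover, as $t\to\infty$,

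$$\begin{aligned}&|U'(t)|\asymp U(t)/t,\qquad t^n(U(t)/t)^p\asymp U(t)&&\text{in Case I},\\ &t^{2-n}\textstyle\int_{B_t}V^s\asymp U(t)&&\text{in Case II}.\end{aligned}\tag{2.2}$$

### 2.2. The functional

Let $A=\int_{\mathbb R^n}U^q$. This equals $\int|\nabla U|^p$ in Case I and $\int V^{s+1}$ in Case II. With $\theta=q/(q-p)$, put

$$N(w)=\frac{\|w\|^p}{A},\qquad M(w)=\frac1A\int_\Omega(Tw)_+^q,\qquad E=N^\theta M^{1-\theta}$$

on the open cone $X=\{M>0\}\subset\mathcal B$. The functional $E$ is $C^1$ and homogeneous of degree zero. The extremality statements in (F1) and (F2) give $E\ge1$. For a solution, with $w=u$ in Case I and $w=v^s$ in Case II, we have $N=M=E=A^{-1}\int u^q$.

To $w\in X$ associate the probability measure

$$\mu(w)=\frac{(Tw)_+^q\,dx}{A\,M(w)} .$$

We metrize weak convergence of probability measures on $\overline\Omega$ by

$$|\mu-\mu'|_*=\sup\Big\{\int\varphi\,d(\mu-\mu'):\operatorname{Lip}\varphi\le1\Big\}.$$

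The set

$$\Sigma_k=\Big\{\frac1k\sum_{i=1}^k\delta_{a_i}:a_i\in\overline\Omega\Big\}$$

is homeomorphic to the $k$-th symmetric product of $\overline\Omega$, a compact polyhedron. The points $a_i$ need not be distinct.

For a $C^1$ functional $F$ on $X$ that is homogeneous of degree zero, define its *slope* to be $\|w\|\,\|F'(w)\|$, and put $F^c=\{F<c\}$. A *PS sequence at level $c$* is a sequence along which $F\to c$ and the slope tends to zero.

**Lemma 2.1.** *In Case II, let $u\in D^{1,\bar p}(\mathbb R^n)$ and $v\in D^{1,\bar p'}(\mathbb R^n)$ be nonnegative, vanish on $\{x_n<0\}$, and solve the system in $\{x_n>0\}$. Then $u=0$.*

*Proof.* By Sobolev's inequality, $u\in L^{r+1}$ and $v\in L^{s+1}$. After odd reflection, $-\Delta u=|v|^{s-1}v$ and $-\Delta v=|u|^{r-1}u$ in $\mathbb R^n$.

We first prove regularity. The quantity

$$e(t)=\sup_x\int_{B_t(x)}\big(|u|^{r+1}+|v|^{s+1}\big)$$

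tends to zero with $t$. On $B_t(x)$, write each of $u,v$ as the Newtonian potential of its right-hand side restricted to that ball, plus a harmonic function. The Hardy–Littlewood–Sobolev inequality and the mean value property give

$$e(\lambda t)\le C\lambda^n e(t)+Ce(t)^{q/p}+Ce(t)^{p'/q'}\qquad(0<\lambda\le\tfrac12).$$

Both $q/p$ and $p'/q'$ exceed one. Given $\alpha<n$, we can thus fix λ so that $e(\lambda t)\le\lambda^\alpha e(t)$ for small $t$. Hence $e(t)\le C_\alpha t^\alpha$ for $t\le1$. By Hölder's inequality, $\int_{B_t(x)}(|\Delta u|+|\Delta v|)\le C_\alpha t^\alpha$. Taking $\alpha>n-2$ shows that $u,v$ are locally Hölder continuous. By Schauder theory they are $C^2$.

In the upper half-space, the vector field

$$Y=\partial_nu\,\nabla v+\partial_nv\,\nabla u-\Big(\nabla u\cdot\nabla v-\frac{u^{r+1}}{r+1}-\frac{v^{s+1}}{s+1}\Big)e_n$$

is integrable and divergence free. On the boundary, $Y\cdot e_n=\partial_nu\,\partial_nv\ge0$. Testing against cutoffs of large balls gives $\int_{\{x_n=0\}}\partial_nu\,\partial_nv=0$. If $u\not\equiv0$, then $v\not\equiv0$, and Hopf's lemma makes the integrand positive. This is a contradiction. ∎

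The next lemma is a form of Struwe's global compactness theorem. For Case I compare [MW].

**Lemma 2.2.** *Let $(w_j)$ be a PS sequence for $E$ at level $c$, scaled so that $N(w_j)=M(w_j)$. Along a subsequence, $Tw_j\rightharpoonup u_0$, where $u_0$ is zero or (the first component of) a solution, and*

$$(Tw_j)_+^q\,dx\rightharpoonup u_0^q\,dx+A\sum_{i=1}^k\delta_{a_i}$$

*for some $k\ge0$ and $a_i\in\overline\Omega$. In particular, $c=k+A^{-1}\int u_0^q$.*

*Proof.* Put $u_j=Tw_j$. We have $\|w_j\|^p\to Ac>0$ and $\theta p=(\theta-1)q$. The slope condition therefore reads

$$\begin{aligned}&-\Delta_pu_j-(u_j)_+^{q-1}\to0\ \text{ in }W^{-1,p'}&&\text{in Case I},\\ &|w_j|^{p-2}w_j-v_j\to0\ \text{ in }L^{s+1},\quad v_j=T\big((u_j)_+^r\big)\ge0,&&\text{in Case II}.\end{aligned}$$

In both cases $(w_j)_-\to0$ in $\mathcal B$, so $(u_j)_-\to0$ in $L^q$.

Extend $u_j$ by zero and apply (F3). Since each profile is nonzero, its rescaled domains converge, along a subsequence, to a dilated translate of Ω, to a half-space, or to $\mathbb R^n$. The first possibility occurs for at most one profile and corresponds to $u_0$. In the other two, $h_j^i\to0$.

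Each profile is nonnegative and vanishes outside its limit domain. It also solves the problem in that domain:

* In Case I, the rescaled gradients converge almost everywhere along a subsequence. This follows from the theorem of Boccardo and Murat [BM], which applies when the $p$-Laplacians are the sum of a sequence bounded in $L^1_{\rm loc}$ and one converging in $W^{-1,p'}_{\rm loc}$. We can then pass to the limit in the equation.
* In Case II, $v_j$ is bounded in $D^{1,\bar p'}$. Rescale $v_j$ with the factor $h^{n/(s+1)}$ and $w_j$ with the factor $h^{n/p}$; this preserves the equations and the norms. By Rellich's theorem, a subsequence of the rescaled $(u_j,v_j)$ converges almost everywhere to some $(u,v)$. The rescaled $w_j$ then converge weakly to $v^s$, and we can pass to the limit.

Half-spaces are excluded by (F1) and Lemma 2.1. By (F1) and (F2), each profile on $\mathbb R^n$ has $\int(u^i)^q=A$. Orthogonality now shows that there are finitely many profiles and that their $q$-th powers add, up to an error tending to zero in $L^1$. Finally, $u_0$ is zero or positive by the strong maximum principle. ∎

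## 3. Test functions

### 3.1. Subadditivity

For nonnegative $w_1,\dots,w_k\in\mathcal B$ define

$$w=w_1\oplus\dots\oplus w_k=\Big(\sum_iw_i^p\Big)^{1/p}.$$

This operation is associative, commutative and continuous in $\mathcal B$. It satisfies

$$N(w)\le\sum_iN(w_i),\qquad (Tw)^q\ge\Big(\sum_i(Tw_i)^p\Big)^{q/p}\ge\sum_i(Tw_i)^q. \tag{3.1}$$

In Case I, we have $\nabla w=\sum(w_i/w)^{p-1}\nabla w_i$ on $\{w>0\}$, so Hölder's inequality gives $|\nabla w|^p\le\sum|\nabla w_i|^p$. In Case II, the first relation is an equality, and the second follows from Minkowski's inequality and positivity of the Green function.

Since $N=E^{1/\theta}M^{1-1/\theta}$, (3.1) and Hölder's inequality give, for nonzero $w_i$,

$$N(w)\le\Big(\sum E(w_i)\Big)^{1/\theta}\Big(\sum M(w_i)\Big)^{1-1/\theta}\le\Big(\sum E(w_i)\Big)^{1/\theta}M(w)^{1-1/\theta}.$$

Thus

$$E(w_1\oplus\dots\oplus w_k)\le E(w_1)+\dots+E(w_k). \tag{3.2}$$

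### 3.2. One and two bubbles

For large $R$ put $\psi_R=(U-U(R))_+$ and $\lambda=R/\rho$. For $a\in K$ define

$$\psi_{a,R}=\lambda^{n/q}\psi_R(\lambda(\cdot-a)),\qquad \phi_a=\begin{cases}\psi_{a,R}&\text{in Case I},\\ \lambda^{n/p}(V^s\mathbf 1_{B_R})(\lambda(\cdot-a))&\text{in Case II}.\end{cases}$$

These functions vanish outside $B_\rho(a)\subset\Omega$. We have

$$N(\phi_a)\le1,\qquad T\phi_a\ge\psi_{a,R},\qquad\int\psi_R^q\ge A-qU(R)\int U^{q-1}. \tag{3.3}$$

In Case II the middle inequality is the maximum principle on $B_\rho(a)$. By (2.1), for large $R$,

$$E(\phi_a)\le1+C_0U(R). \tag{3.4}$$

**Lemma 3.1.** *There are $c_*\in(0,1)$ and $R_0$, depending only on $n$ and the exponents, such that*

$$E(t\phi_a\oplus t'\phi_{a'})\le2-U(R)$$

*whenever $R\ge R_0$, $a,a'\in K$, $|a-a'|\le c_*\rho$, and $t,t'\ge0$ are not both zero.*

*Proof.* Translate and dilate by λ so that the centres are $0$ and $z$. The domain now contains $B_R(0)\cup B_R(z)$. Put $L=|z|$, and normalize $t^p+t'^p=2$. Write $w=w_1\oplus w_2$ for the function in question.

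If the lemma fails, there is a sequence of such configurations, possibly in varying domains, with $R\to\infty$, $L/R\to0$ and $E(w)>2-U(R)$. By (3.1) and (3.3),

$$N(w)\le2,\qquad M(w)\ge(t^q+t'^q)(1-CU(R))\ge2-2CU(R). \tag{3.5}$$

It follows that $M(w)\to2$ and, by strict convexity, that $t,t'\to1$. If $z\to z_0$ along a subsequence, then (3.1) and Fatou's lemma give

$$2A\ge\int\big(U^p+U(\cdot-z_0)^p\big)^{q/p}>2A .$$

Hence $L\to\infty$. By (2.1), $U(R)=o(U(L))$.

*Case I.* On the ball $B_{L/4}(z/2)$ we have $w_i\asymp U(L)$ and $|\nabla w_i|\asymp U(L)/L$. Also $\nabla w_1\cdot\nabla w_2<0$ there, because $x\cdot(x-z)<0$. The two vectors $(w_i/w)^{p-1}\nabla w_i$ thus have comparable lengths and form an obtuse angle. So on this ball

$$|\nabla w|\le(1-c)\sum_i(w_i/w)^{p-1}|\nabla w_i|\le(1-c)\big(|\nabla w_1|^p+|\nabla w_2|^p\big)^{1/p}.$$

Elsewhere the same bound holds with $c=0$. Integrating and using (2.2) gives $N(w)\le2-cU(L)$.

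*Case II.* We have $w\ge w_1$ everywhere. On $B_{L/2}(z)$ we have $w_1\le2w_2$, because $V$ is radially decreasing. Hence $w-w_1\ge cw_2$ there. The Green function of the domain dominates that of $B_R(0)$, which is at least $cL^{2-n}$ on $B_1(0)\times B_{L/2}(z)$. By (2.2),

$$Tw\ge t\psi_R+cL^{2-n}\int_{B_{L/2}}V^s\ge t\psi_R+cU(L)\qquad\text{on }B_1(0).$$

Also $Tw\ge t\psi_R$ everywhere, $\psi_R\ge c$ on $B_1(0)$, and

$$\int_{|x|>L/2}U^q\le U(L/2)\int_{|x|>L/2}U^{q-1}=o(U(L)).$$

Together with (3.3), these give $\int_{B_{L/2}(0)}(Tw)^q\ge t^qA+cU(L)$. The same argument applies to the disjoint ball $B_{L/2}(z)$. Hence $M(w)\ge2+cU(L)$.

In either case, combining with (3.5) gives $E(w)\le2-cU(L)+CU(R)$. This is eventually less than $2-U(R)$, a contradiction. ∎

### 3.3. Many bubbles

Let $\Delta^{k-1}$ be the standard simplex. The *symmetric join* $J_k$ is the quotient of $K^k\times\Delta^{k-1}$ obtained by permuting the pairs $(a_i,t_i)$ and forgetting $a_i$ when $t_i=0$. Coincident points are not merged. These spaces are compact, and

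$$\emptyset=J_0\subset J_1=K\subset J_2\subset\cdots .$$

On $O_k=J_k\setminus J_{k-1}$ there is a continuous map

$$e_k:O_k\to\Sigma_k,\qquad e_k[a,t]=\frac1k\sum_i\delta_{a_i}.$$

Define continuous maps, compatible with the inclusions, by

$$f_R:J_k\to X,\qquad f_R[a,t]=t_1^{1/p}\phi_{a_1}\oplus\dots\oplus t_k^{1/p}\phi_{a_k}.$$

**Proposition 3.2.** *There is an integer $m$ with $2\le m\le C|\Omega|\rho^{-n}$ and the following property. Given $\delta>0$, for every sufficiently small $\varepsilon>0$ and then every sufficiently large $R$:*

1. *$E\circ f_R<k+\varepsilon$ on $J_k$, for $1\le k\le m$.*
2. *$E\circ f_R<m+1$ on $J_{m+1}$.*
3. *If $1\le k\le m$, $\sigma\in J_k$ and $E(f_R\sigma)\ge k-\varepsilon$, then $\sigma\in O_k$ and $|\mu(f_R\sigma)-e_k(\sigma)|_*<\delta$.*

*Proof.* Statement 1 follows from (3.2) and (3.4).

Let $m_0$ be the largest size of a subset of $K$ whose mutual distances exceed $c_*\rho$. Comparing volumes gives $m_0\le C|\Omega|\rho^{-n}$. Put $m=\lceil(2C_0+1)m_0\rceil$.

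Given $m+1$ points with positive weights, repeatedly remove pairs at distance at most $c_*\rho$ until at most $m_0$ points remain. Apply (3.2) to this grouping, using Lemma 3.1 for the pairs and (3.4) for the remaining points. We obtain

$$E(f_R\sigma)\le m+1+\Big(C_0m_0-\frac{m+1-m_0}{2}\Big)U(R)<m+1 .$$

If a weight vanishes, statement 1 applies instead. This proves statement 2.

For statement 3, consider any sequence with $\varepsilon\to0$, $R\to\infty$ and $E(w)\ge k-\varepsilon$, where $w=f_R[a,t]$. Since $N(w)\le1$, we have $M(w)\le(k-\varepsilon)^{1-q/p}$. On the other hand,

$$(Tw)^q\ge\sum_it_i^{q/p}\psi_{a_i,R}^q,\qquad \int\psi_{a_i,R}^q\to A,\qquad \sum_it_i^{q/p}\ge k^{1-q/p}.$$

The last inequality is strict unless all $t_i=1/k$. Thus $t_i\to1/k$ for all $i$, and the two sides of the first inequality differ by $o(1)$ in $L^1$. Each $\psi_{a_i,R}^q$ concentrates at $a_i$, so $|\mu(w)-e_k[a,t]|_*\to0$. ∎

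## 4. Cycles in symmetric joins

Assume $b=b(\Omega)>0$, and choose a prime ℓ attaining the maximum in its definition.

Suppose ℓ is odd and $H_*(K;\mathbb F_\ell)$ lies in even degrees. Then the integral homology has no ℓ-torsion, since such torsion contributes in two consecutive degrees. So $b$ is the total reduced rational Betti number, and the prime 2 also attains the maximum. In this situation replace ℓ by 2.

From now on, coefficients are in $\mathbb F=\mathbb F_\ell$. By our choice of ℓ, there are $d\ge1$, $x\in H_d(K)$ and $\xi\in H^d(\overline\Omega)=H^d(K)$ with

$$\langle\xi,x\rangle=1,\qquad(-1)^d=-1\ \text{ in }\mathbb F. \tag{4.1}$$

Represent ξ by a map $g$ from $\overline\Omega$ to an Eilenberg–MacLane space $K(\mathbb F,d)$ that is a topological abelian group. The map $\frac1k\sum\delta_{a_i}\mapsto\sum g(a_i)$ defines a class $\xi_k\in H^d(\Sigma_k)$. Its pullback to $K^k$ is $\sum_i\pi_i^*\xi$, where the $\pi_i$ are the projections.

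For a space $Y=P\cup O$ covered by two open sets, and a class $\zeta\in H^d(O)$, let $D_{Y;P,O}$ be the composition

$$H_j(Y)\xrightarrow{\ \partial\ }H_{j-1}(P\cap O)\xrightarrow{\ \zeta\cap\ }H_{j-1-d}(P\cap O)\longrightarrow H_{j-1-d}(P), \tag{4.2}$$

where ∂ is the Mayer–Vietoris boundary. This operation is natural for maps that respect the covers and the classes.

On $J_k$, $k\ge2$, put $\tau=k\min_it_i$. Then $O_k=\{\tau>0\}$. For $0<\kappa\le1$ let $P_\kappa=\{\tau<\kappa\}$. When $\tau<1$, write

$$t=(1-\tau)t'+\tau\,(1/k,\dots,1/k),\qquad t'\in\partial\Delta^{k-1}.$$

The map $\varrho[a,t]=[a,t']$ is a deformation retraction of $P_\kappa$ onto $J_{k-1}$. In these coordinates

$$P_\kappa\cap O_k\cong\Lambda\times(0,\kappa),\qquad\Lambda=(K^k\times\partial\Delta^{k-1})/\mathfrak S_k .$$

Using $\zeta=e_k^*\xi_k$, define

$$D_k=\varrho_*D_{J_k;P_\kappa,O_k}:H_j(J_k)\to H_{j-d-1}(J_{k-1}).$$

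By naturality, $D_k$ does not depend on κ.

**Lemma 4.1.** *The image of $D_2D_3\cdots D_m:H_{>0}(J_m)\to H_*(K)$ contains $H_{>0}(K)$.*

*Proof.* **Step 1: computing $D_k$.** Let $Q_k=\{t_1>\dots>t_k>0\}\subset\Delta^{k-1}$. This is an open $(k-1)$-simplex, and $K^k\times Q_k$ is an open subset of $J_k$. For $c\in Q_k$, excision and the Künneth theorem define

$$\chi_k:H_j(J_k)\to H_j\big(J_k,J_k\setminus(K^k\times\{c\})\big)\cong H_{j-k+1}(K^k).$$

This map does not depend on $c$, and $\chi_1$ is the identity. Let $\mathrm{pr}:K^k\to K^{k-1}$ forget the last point. We claim that for homogeneous $Z$,

$$\chi_{k-1}D_kZ=\pm\,\mathrm{pr}_*\Big(\big(\textstyle\sum_i\pi_i^*\xi\big)\cap\chi_kZ\Big). \tag{4.3}$$

The coordinates $(t',\tau)$ identify $Q_k$ with $Q_{k-1}\times(0,1)$. Take $c=(c',\kappa/2)$. The set $K^k\times Q_{k-1}$ is open in Λ, so localization at $c'$ defines in the same way a map $\chi^\Lambda:H_{j-1}(\Lambda)\to H_{j-k+1}(K^k)$. We now follow the three maps that make up $D_k$.

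* Up to sign, ∂ is the localization $H_j(J_k)\to H_j(J_k,J_k\setminus\{\tau=\kappa/2\})\cong H_{j-1}(\Lambda)$. Localizing first in τ and then in $t'$ gives $\chi^\Lambda\partial=\pm\chi_k$.
* Up to sign, $\chi^\Lambda$ commutes with cap products, and $e_k^*\xi_k$ restricts to $\sum\pi_i^*\xi$.
* The preimage of $K^{k-1}\times Q_{k-1}$ under $\varrho:\Lambda\to J_{k-1}$ is $K^k\times Q_{k-1}$, and there $\varrho=\mathrm{pr}\times\mathrm{id}$. Hence $\chi_{k-1}\varrho_*=\mathrm{pr}_*\chi^\Lambda$.

This proves (4.3).

The map $\mathrm{pr}_*$ kills any cross product whose last factor has positive degree. Iterating (4.3) therefore gives $D_2\cdots D_m=\Pi\chi_m$, where Π is a linear map satisfying

$$\Pi(y_1\times\dots\times y_m)=\pm\langle\xi,y_2\rangle\cdots\langle\xi,y_m\rangle\,y_1 \tag{4.4}$$

for homogeneous classes $y_i$ of positive degree. Here $\langle\xi,y\rangle=0$ if $\deg y\ne d$.

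**Step 2: constructing cycles.** We use normalized singular chains and the Eilenberg–Zilber shuffle product ×. On chains, this product is natural, associative and graded commutative. We use the same letters for classes and representing cycles. Let $\varsigma_i$ interchange factors $i$ and $i+1$ of $K^m$, and let $\varsigma$ be the interchange on $K^2$.

The shuffles in $x\times x$ are indexed by lattice paths from $(0,0)$ to $(d,d)$. Let $z_0$ be the sum of the terms whose path starts horizontally. Reflection of a path multiplies its sign by $(-1)^{d^2}$. So by (4.1),

$$x\times x=z_0+(-1)^d\varsigma_\#z_0=(1-\varsigma_\#)z_0 .$$

Let $y$ be a cycle of degree $d'>0$ with $\langle\xi,y\rangle=0$, and put $\epsilon=-(-1)^{dd'}$. Then

$$y\times x+\epsilon\,x\times y=(1-\varsigma_\#)(y\times x).$$

Let $z$ be either of the cycles

$$x^{\times m}\qquad\text{or}\qquad\sum_{j=0}^{m-1}\epsilon^j\,x^{\times j}\times y\times x^{\times(m-1-j)}. \tag{4.5}$$

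For each $i$, the chain $z$ lies in the image of $1-\varsigma_{i\#}$. To see this, apply the first identity to the terms with $x$ in both positions $i$ and $i+1$, and the second identity to the remaining two terms. Also $\mathrm{pr}_\#z=0$, since a point has no normalized chains of positive degree.

Regard $\overline Q_m$ as an affine singular simplex, and let $\pi:K^m\times\overline Q_m\to J_m$ be the natural map. We claim that $Z=\pi_\#(z\times\overline Q_m)$ is a cycle. Its boundary is a sum over the facets of $\overline Q_m$.

* On the facet $t_i=t_{i+1}$, the map π is invariant under $\varsigma_i$. It therefore kills the image of $1-\varsigma_{i\#}$.
* On the facet $t_m=0$, the map π factors through pr.

Every facet thus contributes zero, which proves the claim.

By construction $\chi_m[Z]=\pm[z]$. By (4.4), $D_2\cdots D_m[Z]$ equals $\pm x$ for the first choice in (4.5) and $\pm y$ for the second. These classes span $H_{>0}(K)$. ∎

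## 5. Homology between the bubbling levels

Let $m$ be as in Proposition 3.2. For Theorem A we need the next proposition only with $F=E$.

**Proposition 5.1.** *Let $F\in C^1(X)$ be homogeneous of degree zero, with $F\ge E$, and with $F=E$ on $f_R(J_{m+1})$ for large $R$. Suppose that, for $k=1,\dots,m$, every PS sequence $(w_j)$ for $F$ at level $k$ satisfies $\operatorname{dist}(\mu(w_j),\Sigma_k)\to0$. Then there are numbers $k<\alpha_k<\beta_k<k+1$ such that*

$$\sum_{k=1}^m\dim H_*(F^{\beta_k},F^{\alpha_k})\ge b .$$

*Proof.* **Choice of constants.** Compact polyhedra are absolute neighbourhood retracts. So we can fix $\delta>0$ such that, for each $k\le m$, the $2\delta$-neighbourhood of $\Sigma_k$ in the space of probability measures admits a retraction $r_k$ onto $\Sigma_k$. Put

$$W_k=\{w\in X:\operatorname{dist}(\mu(w),\Sigma_k)<2\delta\},\qquad\zeta_k=(r_k\circ\mu)^*\xi_k\in H^d(W_k).$$

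By hypothesis there is $\gamma>0$ such that, for $k\le m$, the slope of $F$ is at least γ wherever $|F-k|\le\gamma$ and $\operatorname{dist}(\mu,\Sigma_k)\ge\delta$.

A partition of unity gives a locally Lipschitz vector field $\mathcal V$ on $X$ with

$$\|\mathcal V(w)\|\le\|w\|,\qquad F'\mathcal V\ge0,\qquad F'\mathcal V\ge\gamma/2\ \text{ wherever the slope is at least }\gamma .$$

Let $\eta_t$ be the flow of $-\mathcal V$. Along an orbit, $\|w\|$ changes at most exponentially. Also $E\le F$ stays bounded, so $\|(Tw)_+\|_q\ge c\|w\|$. The flow therefore exists for all $t\ge0$. Differentiating the density of μ in $L^1$ gives

$$|\mu(\eta_tw)-\mu(w)|_*\le C_1t\qquad(w\in F^{m+1}).$$

Set $t_0=\delta/C_1$. Choose $\varepsilon<\min(\frac12,\gamma,\gamma t_0/4)$ and then $R$ so that Proposition 3.2 applies and $F\circ f_R=E\circ f_R$. Write $f=f_R$.

Put $\alpha_k=k+\varepsilon$, and $\beta_k=k+1-\varepsilon$ for $k<m$. By compactness, we can choose $\beta_m\in(\alpha_m,m+1)$ with $f(J_{m+1})\subset F^{\beta_m}$. Finally let

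$$Y_k=F^{k-\varepsilon}\cup W_k .$$

Proposition 3.2 gives $f(J_k)\subset F^{\alpha_k}\cap Y_k$. We say that $Z\in H_*(J_k)$ *dies in* a set $Y\supset f(J_k)$ if $f_*Z=0$ in $H_*(Y)$.

**Step 1: if $Z\in H_*(J_k)$ dies in $F^{\alpha_k}$, then it dies in $Y_k$.**

We have $\eta_{t_0}(F^{\alpha_k})\subset Y_k$. Otherwise some orbit would satisfy $|F-k|\le\varepsilon$ and $\operatorname{dist}(\mu,\Sigma_k)\ge\delta$ throughout $[0,t_0]$. Along it $F$ would drop by at least $\gamma t_0/2>2\varepsilon$, which is impossible. Hence $(\eta_{t_0}f)_*Z=0$ in $H_*(Y_k)$.

By Proposition 3.2(3), $\eta_tf(J_k)\subset Y_k$ for $0\le t\le t_0$. Thus $f$ and $\eta_{t_0}f$ are homotopic as maps into $Y_k$, and $Z$ dies there.

**Step 2: if $k\ge2$ and $Z$ dies in $Y_k$, then $D_kZ$ dies in $F^{\beta_{k-1}}=F^{k-\varepsilon}$.**

By Proposition 3.2(3), the open sets

$$P=\{\sigma\in J_k:F(f\sigma)<k-\varepsilon\},\qquad O=\{\sigma\in O_k:|\mu(f\sigma)-e_k(\sigma)|_*<\delta\}$$

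cover $J_k$. For $\sigma\in O$, the segment from $\mu(f\sigma)$ to $e_k(\sigma)$ lies in the domain of $r_k$. Hence $r_k\mu f$ is homotopic to $e_k$ on $O$, and $f^*\zeta_k=e_k^*\xi_k$ there.

Since $P\supset J_{k-1}$, compactness gives $P\supset P_\kappa$ for some $\kappa>0$. Apply the naturality of (4.2) to

$$(J_k;P_\kappa,O_k)\longrightarrow(J_k;P,O_k)\longleftarrow(J_k;P,O)\xrightarrow{\ f\ }(Y_k;F^{k-\varepsilon},W_k).$$

The middle arrow is the identity on both $J_k$ and $P$. Therefore

$$f_*D_kZ=D_{Y_k;F^{k-\varepsilon},W_k}(f_*Z)=0\qquad\text{in }H_*(F^{k-\varepsilon}).$$

**Step 3: no nonzero class of $H_*(J_1)$ dies in $Y_1$.**

Since $F\ge1$, we have $Y_1=W_1$. As in Step 2, $r_1\mu f$ is homotopic to the inclusion $K\to\overline\Omega=\Sigma_1$. This inclusion is a homotopy equivalence, so $f_*:H_*(K)\to H_*(Y_1)$ is injective.

**Step 4: counting.**

Let $n_k=\dim H_*(F^{\beta_k},F^{\alpha_k})$; we may assume these are finite. By Lemma 4.1 there is a $b$-dimensional subspace $\mathcal Z\subset H_{>0}(J_m)$ on which $D_2\cdots D_m$ is injective.

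The inclusion $J_m\to J_{m+1}$ is null-homotopic: add a fixed point of $K$ and move all the weight to it. Hence all of $\mathcal Z$ dies in $F^{\beta_m}$.

The kernel of $H_*(F^{\alpha_k})\to H_*(F^{\beta_k})$ has dimension at most $n_k$. So if a subspace of $H_*(J_k)$ dies in $F^{\beta_k}$, then a subspace of it of codimension at most $n_k$ dies in $F^{\alpha_k}$. By Step 1, this smaller subspace dies in $Y_k$. If $k\ge2$, Step 2 shows that its image under $D_k$ dies in $F^{\beta_{k-1}}$.

Apply this for $k=m,m-1,\dots,1$. We obtain $\mathcal Z'\subset\mathcal Z$, of codimension at most $\sum n_k$, such that $D_2\cdots D_m\mathcal Z'$ dies in $Y_1$. Step 3 and injectivity give $\mathcal Z'=0$. Thus $\sum n_k\ge b$. ∎

**Proof of Theorem A.** Suppose there is no solution with $\int u^q\le A(m+1)$. By Lemma 2.2, every PS sequence for $E$ at a level $c\le m+1$ has $c\in\mathbb N$ and $\operatorname{dist}(\mu(w_j),\Sigma_c)\to0$. So Proposition 5.1 applies with $F=E$.

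The interval $[\alpha_k,\beta_k]$ contains no integer. Hence the slope is bounded away from zero on $\{\alpha_k\le E\le\beta_k\}$. A flow constructed as above then deforms $E^{\beta_k}$ into $E^{\alpha_k}$ while preserving both sets. Thus $H_*(E^{\beta_k},E^{\alpha_k})=0$ for all $k$, contradicting $b>0$.

There is therefore a solution with $\int u^q\le A(m+1)\le C|\Omega|\rho^{-n}$. ∎

## 6. Proof of Theorem B

We are in Case I with $p=2$ and $q=2n/(n-2)$. We use one more known result. It goes back to Schoen's blow-up analysis; see [Li], and [BLR, R2] for the Dirichlet problem.

**(F4)** Let $\nu_j\uparrow q$, and let $u_j$ be positive solutions of $-\Delta u_j=u_j^{\nu_j-1}$ that are bounded in $H_0^1(\Omega)$. Along a subsequence, either $u_j$ converges strongly to a solution of (I), or $u_j\rightharpoonup0$ and $\|u_j\|^2/A$ converges to an integer.

We may assume that $b>0$, that (I) has finitely many solutions, and, by scaling, that $|\Omega|=1$. For $2<\nu\le q$ and $w\in X$ put

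$$E_\nu(w)=\frac1A\Big(\frac{\|w\|}{\|w_+\|_\nu}\Big)^n,\qquad G(w)=\frac{\|w\|_2^2}{\|w\|^2}.$$

Then $E_q=E$, and $E_\nu$ decreases pointwise to $E$ as $\nu\uparrow q$.

**Step 1: moving the solutions off the integer levels.** Choose $g_0>0$ such that $\|u\|_2^2\ge3g_0A(m+2)$ for every solution $u$. We claim that there is $\gamma_0>0$ such that, for all $\nu\le q$ close to $q$,

$$\text{the slope of }E_\nu\text{ is at least }\gamma_0\ \text{ on }\ \{E_\nu\le m+2,\ g_0\le G\le2g_0\}. \tag{6.1}$$

Otherwise there are $\nu_j\to q$ and $w_j$ in these sets with slopes tending to zero. Normalize $\|w_j\|^2=\int(w_j)_+^{\nu_j}$. Then

$$A+o(1)\le\|w_j\|^2\le A(m+2)+o(1),\qquad-\Delta w_j-(w_j)_+^{\nu_j-1}\to0\ \text{ in }H^{-1}.$$

A weak limit of $w_j$ is zero or a solution. By Rellich's theorem, every limit point of $G(w_j)$ is then either $0$ or at least $3g_0$. This contradiction proves (6.1).

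Take a smooth $h:\mathbb R\to[0,1]$ with $h=0$ on $(-\infty,g_0]$ and $h=1$ on $[2g_0,\infty)$. Define

$$F_\nu=E_\nu+\omega\,h\circ G,\qquad F=F_q .$$

Here $\omega>0$ is chosen so that the slope of $\omega\,h\circ G$ is at most $\gamma_0/2$, and $E(u)+\omega\notin\mathbb Z$ for every solution $u$.

By (6.1), critical points of $F_\nu$ at levels at most $m+1$ avoid $\{g_0\le G\le2g_0\}$. The same holds for all late terms of a PS sequence at such a level. Outside that set, $F_\nu-E_\nu$ is locally constant.

Consider a PS sequence for $F$ at an integer level $k\le m$. Along a subsequence it is a PS sequence for $E$, so Lemma 2.2 applies. If its weak limit were a solution $u$, then eventually $G>2g_0$, and $k\in E(u)+\omega+\mathbb Z$. This is excluded by the choice of ω. So the weak limit is zero, $G\to0$, and $\operatorname{dist}(\mu,\Sigma_k)\to0$.

Also $G\to0$ uniformly on $f_R(J_{m+1})$ as $R\to\infty$. Indeed, $\|f_R\sigma\|_2=\|\phi_a\|_2\to0$, while $\|f_R\sigma\|$ is bounded below by (3.1), (3.3) and Sobolev's inequality.

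Thus Proposition 5.1 applies to $F$ and gives intervals $[\alpha_k,\beta_k]\subset(k,k+1)$. Let $s_k$ be the number of solutions $u$ with $F(u)\in[\alpha_k,\beta_k]$. It remains to prove

$$\dim H_*(F^{\beta_k},F^{\alpha_k})\le s_k. \tag{6.2}$$

**Step 2: subcritical Morse theory.** Let $\nu<q$ be close to $q$, and restrict $F_\nu$ to $\{w\in X:\|w\|=1\}$. This does not change the homotopy types of its sublevel pairs. The restriction is $C^2$, and its closed sublevel sets are complete. It satisfies the Palais–Smale condition at levels at most $m+1$, by Step 1 and the compact embedding $H_0^1\subset L^\nu$.

Its critical points with values in $[\alpha_k,\beta_k]$ are multiples of positive solutions $u_\nu$ of $-\Delta u_\nu=u_\nu^{\nu-1}$. These solutions are bounded in $H_0^1$ as $\nu\uparrow q$. The second alternative in (F4) would make $F_\nu(u_\nu)$ tend to an integer, which is impossible. So every such sequence has a subsequence converging strongly to one of the $s_k$ solutions counted above.

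The map $(\nu,w)\mapsto w-(-\Delta)^{-1}w_+^{\nu-1}$ and its derivative in $w$ are continuous on $(2,q]\times H_0^1$. By nondegeneracy and the implicit function theorem, each solution of (I) has a neighbourhood containing exactly one $u_\nu$ for ν near $q$, and this $u_\nu$ is nondegenerate.

The corresponding critical point on the sphere is also nondegenerate. Indeed, its Hessian is a positive multiple of the form $\int(|\nabla\varphi|^2-(\nu-1)u_\nu^{\nu-2}\varphi^2)$ restricted to $u_\nu^\perp$, and this form splits along $\mathbb Ru_\nu\oplus u_\nu^\perp$.

The Morse inequalities now give, for all ν close to $q$,

$$\dim H_*(F_\nu^{\beta_k},F_\nu^{\alpha_k})\le s_k .$$

As $\nu\uparrow q$, the open sets $F_\nu^c$ increase to $F^c$. Singular chains have compact support, so $H_*(F^{\beta_k},F^{\alpha_k})$ is the direct limit of these groups. This proves (6.2). The intervals $[\alpha_k,\beta_k]$ are disjoint, so the number of solutions is at least $\sum_ks_k\ge b$. ∎
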